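\documentclass[11pt,letterpaper]{article}
\usepackage[letterpaper,textwidth=455bp,textheight=650bp,centering]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\hypersetup{hidelinks}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\K}{\mathbb K}
\newcommand{\fa}{\mathfrak a}\newcommand{\fh}{\mathfrak h}\newcommand{\fn}{\mathfrak n}
\newcommand{\fs}{\mathfrak s}\newcommand{\fv}{\mathfrak v}\newcommand{\fr}{\mathfrak r}\newcommand{\fk}{\mathfrak k}
\newcommand{\cC}{\mathcal C}\newcommand{\cG}{\mathcal G}\newcommand{\cQ}{\mathcal Q}\newcommand{\cW}{\mathcal W}
\newcommand{\Cone}{\operatorname{Cone}}\newcommand{\Isom}{\operatorname{Isom}}
\newcommand{\Ad}{\operatorname{Ad}}\newcommand{\tr}{\operatorname{tr}}\newcommand{\Sol}{\mathrm{Sol}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}\newtheorem{prop}[thm]{Proposition}
\newtheorem{mainresult}{Theorem}\renewcommand{\themainresult}{\Alph{mainresult}}
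\newtheorem{maincor}[mainresult]{Corollary}
\theoremstyle{definition}\newtheorem{defn}[thm]{Definition}
\title{Finitely Generated Groups Quasi-isometric to a Connected Lie Group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}\maketitle

\begin{abstract}
Every finitely generated group quasi-isometric to a connected Lie group is virtually an extension of a uniform lattice in a semisimple Lie group by a virtually polycyclic group. When the Lie group is completely solvable, it maps onto the Iwasawa group of a symmetric space, and its modular function is pulled back from this quotient. No assumption is made on the rank or on the nilradical. The proof rests on a theorem about arbitrary completely solvable groups. Away from tree factors and neutral directions, their quasi-isometries induce isometries of the asymptotic cones, and these isometries fold flats only along the walls of a root system.
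\end{abstract}

\section{Introduction}
\subsection{The question and the main theorem}
Eskin, Fisher and Whyte ask which Lie groups are quasi-isometric to finitely generated groups \cite[Question~1.5]{EFW07}. Deng and Ni have shown that a non-unimodular SOL-like group never is \cite{DN26}. Non-unimodularity by itself is no obstruction, since the affine group of the line is isometric to the hyperbolic plane. We prove that symmetric spaces account for every exception, and we describe the finitely generated groups that occur.

A simply connected solvable Lie group is \emph{completely solvable} if all eigenvalues of its adjoint representation are real. Every connected Lie group is quasi-isometric to such a group \cite[Lemma~6.7]{Co08}. We identify a symmetric space $X$ of noncompact type with the Iwasawa subgroup of its isometry group, and we allow $X$ to be a point.

\begin{mainresult}\label{thm:A}
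Let $\Gamma$ be a finitely generated group quasi-isometric to a connected Lie group, and let $S$ be any completely solvable group in the same quasi-isometry class. There is a symmetric space $X$ of noncompact type with the following properties.
\begin{enumerate}
\item There is a surjective homomorphism $p:S\to X$ such that the modular functions satisfy
\begin{equation}\label{eq:mod}
\Delta_S=\Delta_X\circ p .
\end{equation}
\item A subgroup $\Gamma_0$ of finite index in $\Gamma$ fits into an exact sequence
\[
1\longrightarrow\Lambda\longrightarrow\Gamma_0\longrightarrow\Gamma_X\longrightarrow1,
\]
where $\Gamma_X$ is a uniform lattice in $\Isom(X)$, and $\Lambda$ is virtually polycyclic and quasi-isometric to $\ker p$.
\end{enumerate}
\end{mainresult}

The quotient $X$ need not be a direct factor of $S$. For example, $\R^4\rtimes\mathrm{SL}_2(\R)$, with two copies of the standard representation, has uniform lattices. Its completely solvable model has the weights $2,1,1,-1,-1$, and $X$ is the hyperbolic plane. Theorem~\ref{thm:A} does not decide which groups satisfying~\eqref{eq:mod} actually occur. Already for nilpotent $S$ this is tied to the classification of Lie groups up to quasi-isometry, which we do not address.

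\subsection{Relation to the semisimple and polycyclic rigidity theorems}
For nilpotent groups the statement is Gromov's theorem \cite{Gr81}. For symmetric spaces it combines the rank one rigidity theorems with those of Kleiner--Leeb \cite{KL97} and Eskin--Farb \cite{EF97}. Kleiner and Leeb obtained the exact sequence in (2) for the direct product of a symmetric space and a nilpotent group \cite{KL01}. For Heintze groups the statement follows from \cite{Ca17,DFX23,CCMT15}; compare \cite{GSWW26}. We use the results on Heintze groups at the end of the proof.

Eskin, Fisher and Whyte treated $\Sol$ and its non-unimodular deformations \cite{EFW12,EFW13}, and Peng treated unimodular abelian-by-abelian groups \cite{Pe11}. SOL-like groups were studied by Ferragut \cite{Fe22}, by Dymarz, Fisher and Xie \cite{DFX25}, and by Deng and Ni \cite{DN26}. The strongest result so far is the OpenAI theorem that virtual polycyclicity is a quasi-isometry invariant \cite{OA26}. It rests on a height theorem for unimodular completely solvable groups, and corresponds to the case where $X$ is a point. We use that height theorem once, to identify $\Lambda$ after the exact sequence has been constructed.

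Two difficulties appear without unimodularity. First, the volume comparison of \cite{OA26} needs a measure that is invariant both for a quasi-isometry and for its inverse, and such a measure is no longer supplied by Haar measure. Second, the height theorem is false: an isometry of a symmetric space moves the chamber at infinity and folds the height function. We must therefore construct the symmetric space from the quasi-isometries of $S$.

\subsection{Consequences for lattices and for non-unimodular groups}
\begin{maincor}\label{cor:B}
\leavevmode
\begin{enumerate}
\item[(a)] A finitely generated group quasi-isometric to a uniform lattice in a connected Lie group, or to a connected homogeneous Riemannian manifold, has the form given in Theorem~\ref{thm:A}(2). It is virtually polycyclic or contains a nonabelian free group.
\item[(b)] A non-unimodular completely solvable group whose modular function is not pulled back from an Iwasawa quotient is not quasi-isometric to any finitely generated group.
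\end{enumerate}
\end{maincor}
The proof also identifies the root spaces in $\ker p$. Section~\ref{sec:cons} uses this to recover the exclusion of non-unimodular SOL-like groups in \cite{DN26}.

\subsection{A theorem on asymptotic cones}
The roots of $S$ are linear forms on a vector space $\fa$, and the root spaces generate a nilpotent normal subgroup $N$. Each asymptotic cone of $S$ projects to a \emph{model space} $\cC$. This is a union of copies of $\fa$, called flats, with a height map $\pi:\cC\to\fa$. For a symmetric space it is a Euclidean building, and for $\Sol$ it is a horocyclic product of real trees. A \emph{tree summand} is a set of positively proportional roots whose span splits off from the span of the others. It contributes a real tree as a direct factor of $\cC$.

\begin{mainresult}\label{thm:C}
Let $S$ be completely solvable and without tree summands. There are a Euclidean metric on $\fa$, a finite orthogonal group $\cW$ and a normal reflection subgroup $W$ with the following properties.
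\begin{enumerate}
\item Every quasi-isometry of $S$ induces an isometry $g$ of $\cC$. On each flat $\pi g$ is piecewise affine, and all its linear parts lie in one coset of $W$ in $\cW$.
\item Some positive system $\Phi^+$ of $W$ consists of rays through roots. Let $R\lhd S$ be the normal subgroup generated by the root spaces whose roots are not on these rays. Then $g$ descends to the model space of $N/R$.
\end{enumerate}
\end{mainresult}

Tree summands must be set aside in (1), as quasi-isometries of the hyperbolic plane show. Proposition~\ref{prop:summary} includes them.

\subsection{Outline of the proof}
The derivatives of the height function along flats, which we call slopes, can be composed and inverted. To prove that they are orthogonal, it is therefore enough to bound them by a constant independent of the quasi-isometry. Section~\ref{sec:states} compares arbitrary slopes with those of invariant measures, and Section~\ref{sec:slopes} bounds the latter by an exponential filling estimate. Sections~\ref{sec:folds} and~\ref{sec:quotient} analyze the resulting isometries. Section~\ref{sec:factors} identifies the factors of the quotient, and Section~\ref{sec:group} returns to $\Gamma$.

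Several ideas are borrowed. Invariant measures on a space of quasi-isometries go back to Shalom \cite{Sh04}. Their height slopes, and the principle that the range of heights bounds the reach of a path, appear in \cite{OA26}; for slopes in nilpotent groups see also \cite{MST26}. Averaging along root groups while retaining the exponents on a wall is a method of Brown, Fisher and Hurtado \cite{BFH22}. The cycles in Lemma~\ref{lem:circuit} are those behind the exponential filling functions of groups of $\Sol$ type \cite{Gr93}. Proposition~\ref{prop:onesided} follows the topological method of \cite{KL97}, and the description of cones by a valued field follows \cite{KSTT05}.

Constants $C$ and $\theta>0$, and those implicit in $\asymp$, depend only on $S$ and on fixed norms. In particular they never depend on a quasi-isometry.

\section{Model spaces for the asymptotic cones}\label{sec:models}
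\subsection{Roots and summands}
Fix a Cartan subalgebra $\fh$ of $\fs$, and write $\fs=\fh\oplus\bigoplus_{\alpha\in\Phi}\fn_\alpha$ for the decomposition into generalized root spaces. The $\fn_\alpha$ generate a nilpotent ideal $\fn=\fn_0\oplus\bigoplus\fn_\alpha$, where $\fn_0=\fn\cap\fh$. For the corresponding groups, $S=NH$ and $N\cap H=N_0$. Put $\fa=\fh/\bigcap\ker\alpha$ and let $\pi:S\to\fa$ be the natural homomorphism. For a graded subspace $\fv\subset\fn$ put $\tr\fv=\sum(\dim\fv_\alpha)\alpha\in\fa^*$.

The operator $\Ad h$ acts on $\fn_\alpha$ as $e^{\alpha(\pi h)}$ times a unipotent map, whose norm is polynomial in the intrinsic length $|h|_H$. Every $s\in S$ can be written $nh$, with $|h|_H$ comparable to the length of the image of $s$ in $S/N$, and then \cite{Os02,Co08}
\begin{equation}\label{eq:length}
1+|s|\asymp1+|h|_H+\log(1+\|\log n\|).
\end{equation}

A \emph{wall} is an affine hyperplane of $\fa$ parallel to some $\ker\alpha$. A vector is \emph{regular} if no root vanishes on it, and the components of the regular set are the \emph{chambers}. For a ray $\chi=\pm\R_{>0}\alpha$, let $\fn_\chi$ be the sum of the root spaces on $\chi$, which may be zero, and put $N_\chi=\exp\fn_\chi$. We also write $\chi$ for the unit form on the ray. For regular $b$ put $U(b)=\exp\bigoplus_{\alpha(b)>0}\fn_\alpha$. Then $N=U(-b)N_0U(b)$, and the three factors of an element are polynomial functions of it.

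The \emph{summands} $\Phi_j$ form the finest partition of $\Phi$ for which $\fa^*=\bigoplus\operatorname{span}\Phi_j$. Write $\fa=\bigoplus\fa_j$ for the dual decomposition. A summand is \emph{one-sided} if it lies in an open half-space, and \emph{mixed} otherwise. Tree summands are the one-sided summands of rank one. The groups $N_j$ generated by the root spaces of the summands are normal and commute with each other. The one-sided ones are direct factors of $N$.

\subsection{The models}
An asymptotic cone is given by an ultrafilter and a family of scales $T\to\infty$, whose index we omit. A family $x$ of real numbers has \emph{size} $|x|=\lim T^{-1}\log\|x\|$. The families of size less than $\infty$, modulo those of size $-\infty$, form a real closed field $\K$. Nested balls in $\K$ have a common point. For $v=\sum v_\alpha\in\fn(\K)$ and $a\in\fa$ put
\[
|v|_a=\max_{\alpha\in\Phi\cup\{0\}}\bigl(|v_\alpha|-\alpha(a)\bigr).
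\]
Let $\fn^j$ be the lower central series. For $\rho\ge0$ the set
\[
N(a,\rho)=\{e^v:\ |v\bmod\fn^{j+1}|_a\le j\rho\text{ for all }j\}
\]
is a subgroup of $N(\K)$. Hence $D_a(n)=\inf\{\rho:n\in N(a,\rho)\}$ is an ultrametric length function.

\begin{defn}
The model space $\cC$ consists of the pairs $[n,a]$ with $a\in\fa$ and $n\in N(\K)/N(a,0)$. Its height is $\pi[n,a]=a$. Its \emph{flats} are the translates $nE$ of $E=\{[1,a]\}\cong\fa$. Given a Euclidean metric on $\fa$, the distance in $\cC$ is the infimum of the lengths of finite chains of segments in flats.
\end{defn}

The fixed set of $e^v$ in $E$ is the polyhedron $\{a:|v|_a\le0\}$. The formula $|v|_{[n,a]}=|\Ad(n^{-1})v|_a$ attaches a norm on $\fn(\K)$ to each point of $\cC$, and it is a Lipschitz function of the point. A family $a_T=O(T)$ in $\fa$ defines a \emph{scaling}: the automorphism of $N(\K)$ that multiplies $\fn_\alpha$ by $e^{\alpha(a_T)}$. It acts isometrically on $\cC$ and translates $E$ by $\lim a_T/T$.

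\begin{lem}\label{lem:dist}
\leavevmode
\begin{enumerate}
\item $d([1,a],[e^v,a])\asymp\max(|v|_a,0)\asymp D_a(e^v)$.
\item The map $nh\mapsto([n,\lim\pi h/T],hN)$ is a bi-Lipschitz identification of $\Cone(S)$ with the fibre product $\cC\times_\fa Q$, where $Q$ is the Carnot group $\Cone(S/N)$.
\item Suppose that paths in $S$ stay within distance $O(T)$ of the identity, have length at most $e^{\ell T}$, and have height range of diameter at most $\rho T$. Then their endpoints define points of $\cC$ at distance at most $C(\ell+\rho)$.
\end{enumerate}
\end{lem}
\begin{proof}
A chain of length $\ell$ from $[1,a]$ to $[n,a]$ writes $n$ as a product of elements of groups $N(a',0)$ with $\|a'-a\|\le\ell$. These lie in $N(a,C\ell)$. Conversely, induction on the central series writes an element of $N(a,\ell)$ as a bounded product of root elements in $N(a,C\ell)$. Each of them fixes a point of $E$ within distance $C\ell$ of $a$. This proves (1), and (2) follows from (1) and~\eqref{eq:length}.

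For (3), write the points at integer times as $n_ih_i$ with $|h_i|_H=O(T)$, and translate the initial height to zero. The increments $n_i^{-1}n_{i+1}$ have norm at most $e^{C\rho T+o(T)}$. In a nilpotent group the norm of a product is polynomial in the number of factors and in their largest norm.
\end{proof}

\begin{lem}\label{lem:flat}
Let $\sigma:Y\to\cC$ be continuous, with $Y$ connected. If all the sets $\{\alpha\pi\sigma<s\}$, for $\alpha\in\Phi$ and $s\in\R$, are connected or empty, then $\sigma(Y)$ lies in a flat.
\end{lem}
\begin{proof}
Let $Z$ be a central vector of $\fn$ of weight $\alpha\in\Phi\cup\{0\}$. By induction on dimension, we may assume that $\sigma$ projects into the standard flat of the model for $\fn/\R Z$. Then $\sigma(y)=[e^{c(y)Z},\pi\sigma(y)]$, where $c(y)\in\K$ is defined modulo elements of size at most $\alpha\pi\sigma(y)$. On $\{\alpha\pi\sigma<s\}$ the class of $c(y)$ modulo elements of size at most $s$ is locally constant, by Lemma~\ref{lem:dist}(1), and hence constant. These classes are nested balls. If $c$ is a common point, then $\sigma(Y)\subset e^{cZ}E$.
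\end{proof}

For a union $\Psi$ of summands, let $\pi_\Psi$ be the component of $\pi$ in $\fa_\Psi=\bigoplus_{\Phi_j\subset\Psi}\fa_j$. Let $\cC_\Psi$ be the model built from $\fa_\Psi$ and the quotient of $N$ by the other $N_j$. Lemmas~\ref{lem:dist}(1), \ref{lem:dist}(3) and~\ref{lem:flat} hold for it with the same proofs. Let $Q_\Psi$ be the quotient of $Q$ by the normal subgroup generated by the horizontal directions in $\ker\pi_\Psi$. It is a Carnot group with first layer $\fa_\Psi$. Put
\[
M_\Psi=\cC_\Psi\times_{\fa_\Psi}Q_\Psi .
\]
Its flats are the copies of $Q_\Psi$ over the flats of $\cC_\Psi$. Its \emph{straight lines} are the paths $t\mapsto([n,a+tb],qe^{tb})$, and chains of straight segments define its metric. The \emph{velocity} of a path is the derivative of its height.

The space $M_\Psi$ is the metric quotient of $\Cone(S)$ for the pseudo-distance that measures a chain by the length of its $\pi_\Psi$-image. Indeed, the discarded groups $N_j$ are reached by moving in directions killed by $\pi_\Psi$. The elements of $Q$ at pseudo-distance zero from the identity form a connected subgroup $J$. If $Y$ is horizontal, the group generated by $J$ and $e^{\varepsilon Y}Je^{-\varepsilon Y}$ is a bounded product of these two groups, so it lies within pseudo-distance $O(\varepsilon)$. Letting $\varepsilon\to0$ shows that $Y$ normalizes $J$.

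\begin{lem}\label{lem:tangent}
A Lipschitz path in $M_\Psi$ is tangent to a straight line at every time at which its height is differentiable. Its length equals the length of its height.
\end{lem}
\begin{proof}
An ultralimit of rescaled models is bi-Lipschitz to the model for the product ultrafilter. Every blow-up of the path at the given time has linear height, so it is a straight line by Lemma~\ref{lem:flat}. Thus the metric speed is the norm of the velocity.
\end{proof}
In particular the identification of ultralimits in this proof preserves lengths, and so it is isometric. We shall pass to such limits without further comment.

\subsection{Counting points}
For $Z\subset\cC_\Psi$, consider families of finite sets $Z_T\subset S$ whose limit points project onto a set containing $Z$. The \emph{exponent} $e(Z)$ is the infimum of $\lim T^{-1}\log\#Z_T$. A map between models that is induced by a family of maps $S\to S$ does not increase exponents.

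Let $\fv\subset\fn_\chi$ be a graded real subalgebra, where $\chi$ is a ray of $\Psi$, and let $\chi(a)<0$. Covering the unit ball of $\exp\fv$ by translates of a box with sides $e^{T\alpha(a)+o(T)}$ and comparing Haar measures gives
\begin{equation}\label{eq:exp}
e\bigl(\{[e^v,a]:v\in\fv(\K),\ |v|\le0\}\bigr)=-(\tr\fv)(a).
\end{equation}
Together with the exponential volume bound in $S$, this shows that a ball of radius $\rho$ in $\cC_\Psi$ has exponent $\asymp\rho$ when $\Psi\ne\emptyset$.

\section{From a quasi-isometry to invariant measures}\label{sec:states}
A single flat may be exceptional for a quasi-isometry. We replace it by an invariant measure, for which many flats are mapped in the same way.

Let $\cQ_\kappa$ be the compact space of $\kappa$-Lipschitz $(\kappa,\kappa)$-quasi-isometries of $S$ that fix the identity. Up to a left translation and a controlled bounded error, every quasi-isometry lies in some $\cQ_\kappa$. The group $S$ acts on $\cQ_\kappa$ by $(F\cdot s)(x)=F(s)^{-1}F(sx)$. A \emph{cone map} is the limit of a family $s_TF_T$ with $|s_T|=O(T)$ and all $F_T$ in one $\cQ_\kappa$. The cone maps of a given cone form a group. A \emph{slope} of a cone map $F$ is a Pansu derivative of one of the Lipschitz maps $h\mapsto\pi F(xh)$ on $\Cone(H)$. It is a linear map $\fh\to\fa$. By Pansu's theorem \cite{Pa89}, Fubini's theorem and continuity, the mean velocity of the image of any segment in a direction $Y\in\fh$ lies in the closed convex hull of the values of the slopes at $Y$.

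\begin{defn}
Let $V\le N$ be connected and normalized by $H$. A \emph{$V$-state} is a $VH$-invariant probability measure $\mu$ on some $\cQ_\kappa$. For trivial $V$ we say \emph{state}. Its \emph{drift} is the homomorphism $L(s)=\int\pi F(s)\,d\mu(F)$, also viewed as a linear map $\fh\to\fa$.
\end{defn}

The drift vanishes on $N\cap VH$ by~\eqref{eq:length}. Every state is $N_0$-invariant, since $N_0\subset H$. An ergodic $V$-state is $H$-ergodic by Mautner's lemma.

\begin{lem}\label{lem:real}
\leavevmode
\begin{enumerate}
\item Every slope is the drift of a state on the same $\cQ_\kappa$.
\item Let $\mu$ be an ergodic $V$-state. Given a cone and finitely many $n\in V(\K)$, there is a cone map $F$ with $\pi F(nh)=\pi F(n)+L(h)$ for these $n$ and all $h\in\Cone(H)$.
\item In (2), if $\fv_\alpha\ne0$ for a root $\alpha$, then $\alpha'\circ L$ is a positive multiple of $\alpha$ for some root $\alpha'$.
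\end{enumerate}
\end{lem}
\begin{proof}
A slope $L$ gives maps $F_k\in\cQ_\kappa$ and radii $r_k\to\infty$ with $\pi F_k=L+o(r_k)$ on the $r_k$-ball of $H$. Average the point masses at $F_k\cdot h$ against a smooth bump function at scale $r_k$. Every limit is $H$-invariant, and summation by parts shows that its drift is $L$.

For $Y\in\fh$, the limit of $\pi F(e^{tY})/t$ exists almost everywhere by the ergodic theorem. It is $H$-invariant, because $d(he^{tY},e^{tY})=o(t)$ in a nilpotent group. Hence it equals $L(Y)$. By invariance, the increment along any prescribed segment of length $O(T)$ in direction $Y$ that starts in $VH$ is correct up to $o(T)$, with probability tending to one. A diagonal choice over a countable dense set of chains in $\Cone(H)$ proves (2). The same argument applies to the projection $S\to S/[S,S]$ in place of $\pi$.

Use this stronger form of (2) for $1$ and for $n=e^v$, where $0\ne v\in\fv_\alpha$. The maps $h\mapsto F(h)$ and $h\mapsto F(nh)$ agree exactly on $\{\alpha\ge0\}$. Their $Q$-components have the same abelianization, so they are equal. By Lemma~\ref{lem:flat} their $\cC$-components lie in two flats, which meet in a polyhedron defined by inequalities $\alpha'\ge\text{const}$. The preimage of this polyhedron is the half-space $\{\alpha\ge0\}$. This proves (3).
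\end{proof}

\begin{lem}\label{lem:avg}
Let $\mu$ be a $V$-state with drift $L$. Let $U\le N$ be connected and normalized by $H$, and let $\fh_U$ be the common kernel of its weights. There is a $U$-state on the same $\cQ_\kappa$ whose drift agrees with $L$ on $\fh_U$. If $U=N_\chi\not\subset V$, it can be chosen as an average of $V'$-states with $\dim V'>\dim V$, where $V'$ lies in the normal closure of $U$ and $V$.
\end{lem}
\begin{proof}
The group $UH_U$ is nilpotent. Average $\mu\cdot uh$ over $u$ in the intrinsic $k^C$-ball of $U$ and $h$ in the $k$-ball of $H_U$. For large $C$ these are F\o lner averages, so a limit is $UH_U$-invariant. Since $d(uh,h)=O(\log k)$, the function $h\mapsto\int\pi F(uh)\,d\mu$ differs from $L$ by $O(\log k)$. Thus the limit has drift $L$ on $\fh_U$. Averaging further over $H$, which normalizes $UH_U$, gives the first assertion.

For the second, perform the same averaging on the compact space of pairs $(\nu,\fv')$, where $\fv'$ is a subalgebra of dimension $\dim V$ and $\nu$ is an $\exp\fv'$-invariant probability measure. Start from the point mass at $(\mu,\fv)$. The result is $UH$-invariant. Orbits of one-parameter subgroups of $S$ in a Grassmannian converge, so by Poincar\'e recurrence almost every $\fv'$ is normalized by $UH$. Disintegration over $\fv'$ gives states invariant under $V'=U\exp\fv'$.

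It remains to see that $\fn_\chi\not\subset\fv'$. Let $k$ be least with $\fn_\chi\not\subset\fv+\fn^{k+1}$. Then $U=(U\cap V)(U\cap\exp\fn^k)$. Hence every conjugate $\Ad((uh)^{-1})\fv$ lies in $\fv+\fn^{k+1}$, and so does $\fv'$.
\end{proof}

Let $\Phi_{\rm m}$ and $\Phi_{\rm o}$ be the unions of the mixed and of the one-sided summands. We use the subscripts ${\rm m}$ and ${\rm o}$ for the corresponding subgroups and models.

\begin{prop}\label{prop:descent}
Every drift factors through a map $\fa\to\fa$ that preserves $\fa_{\rm m}$ and $\fa_{\rm o}$. The drift of an ergodic state is invertible. Every cone map induces bi-Lipschitz homeomorphisms of $M_{\rm m}$ and $M_{\rm o}$.
\end{prop}
\begin{proof}
For an ergodic $N$-state, Lemma~\ref{lem:real}(3) gives $L^*\fa^*\supset\fa^*$ inside $\fh^*$. The dimensions force equality, so $L$ vanishes on $\bigcap\ker\alpha$. By Lemma~\ref{lem:avg} every drift vanishes there, and hence every slope does. Lemma~\ref{lem:tangent} shows that cone maps and their inverses are Lipschitz on $M_\Phi$. By Lemma~\ref{lem:real}(2) an ergodic drift is therefore injective on $\fa$.

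For an ergodic $N_{\rm m}$-state, $(L^*)^{-1}$ maps the rays of $\Phi_{\rm m}$ to rays of $\Phi$. It maps a mixed summand into a single summand, which is again mixed. Thus $L\fa_{\rm o}=\fa_{\rm o}$. By Lemma~\ref{lem:avg} all drifts preserve $\fa_{\rm o}$. For an ergodic $N_{\rm o}$-state, $(L^*)^{-1}$ must now map the rays of $\Phi_{\rm o}$ to rays outside $\operatorname{span}\Phi_{\rm m}$, that is, to rays of $\Phi_{\rm o}$. Hence all drifts preserve $\fa_{\rm m}$ as well. The last assertion follows as for $M_\Phi$.
\end{proof}

\section{A bound on slopes independent of the quasi-isometry}\label{sec:slopes}
\subsection{One-sided summands}
When all roots increase in a common direction, the model is contractible and its topology detects the walls.

\begin{prop}\label{prop:onesided}
A cone map induces a homeomorphism of $\cC_{\rm o}=\prod\cC_{\Phi_j}$ that is a product of bi-Lipschitz maps, up to a permutation of the factors. On the factors that are not trees, the Lipschitz constants are at most $C$.
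\end{prop}
\begin{proof}
Write $M=M_{\rm o}$ and $m=\dim Q_{\rm o}$, and let $F$ be the induced homeomorphism of $M$.

\emph{Embedded balls.} The projection $M\to Q_{\rm o}$ has totally disconnected fibres, so compact subsets of $M$ have dimension at most $m$. Choose $b$ on which all roots are positive and put $\phi_t([n,a],q)=([n,a+tb],qe^{tb})$ for $t\ge0$. This is well defined and continuous. By Lemma~\ref{lem:dist}(1), a set of diameter at most $\theta\varepsilon$ is carried into one flat for all $t\ge\varepsilon$. Thus a compact set is carried into finitely many flats for $t\ge\varepsilon$, and into a single flat for large $t$.

Let $B\subset M$ be a topological closed $m$-ball, and let $B'$ be a compact subset of its interior. By the preceding paragraph, $\partial B$ has a null-homotopy whose image meets $B'$ only inside a finite union $P$ of flats. Suppose that $z\in B'\setminus P$. On the union of $B$ and the image of the null-homotopy, collapse the complement of a small disc about $z$. This gives a map to $S^m$, which has degree $\pm1$ on the sphere formed by $B$ and the null-homotopy. It extends to every larger compact set, by the dimension bound. But this sphere is null-homotopic in $M$, a contradiction. Hence $B'\subset P$.

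\emph{Germs of chambers.} Near a point $x$, each flat through $x$ is divided into chambers by the walls through $\pi x$. Two such flats agree on a union of closed faces. Let $c$ be one of these chamber germs. Add to its flat a second flat branching along each wall through $x$. The image of this union lies near $Fx$ in a finite union of flats. Branch points map to points where that union is not a manifold, so $F(\partial c)$ lies in the walls through $Fx$. By invariance of domain, $F(c)$ contains every chamber germ that it meets. Applying this also to $F^{-1}$ shows that $F$ maps chamber germs onto chamber germs, and therefore faces onto faces. The smallest face is the germ of the fibre of $M\to\cC_{\rm o}$. These fibres are connected, so $F$ descends to $\cC_{\rm o}$.

\emph{Affine pieces.} Inside a small chamber, $F$ is a homeomorphism between open subsets of $\fa_{\rm o}$ that respects the germs of faces at every point. The face lattice of an arrangement determines its hyperplanes. Hence $F$ locally maps walls to walls, and by continuity it maps parallel walls to parallel walls. Thus $\chi'\circ F=f_\chi\circ\chi$ for a permutation of the directions of walls and continuous functions $f_\chi$. In a summand of rank at least two, every $\chi$ occurs in a minimal linear relation with at least three terms. Such a relation gives Pexider's equation, so $f_\chi$ is affine.

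The linear symmetries of an irreducible arrangement form a finite group up to scalars. Choose metrics for which all linear isomorphisms between the arrangements of the summands are similarities. On each small chamber, $F$ permutes the summands and is a similarity on those of higher rank. The permutation and the ratios agree on two chambers with a common face of codimension one, so they are constant. Thus $F$ is a product. A similarity of ratio $c$ between two factors takes a unit ball onto a ball of radius $c$, and comparison of exponents gives $c\le C$.
\end{proof}

\subsection{Mixed summands}
A loop of length comparable to $T$ in $\Sol$ can be filled with area $e^{CT}$. If a quasi-isometry multiplied heights by a large factor on four suitable segments, the image loop would need a larger filling. We carry out this argument in general. In this subsection $\pi$, $\fa$ and $\cC$ refer to $\Phi_{\rm m}$.

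Call root vectors $X_0,\dots,X_k$ a \emph{circuit} if the following two conditions hold. Their roots $\alpha_i$ satisfy exactly one linear relation, and its coefficients are positive. Either the $X_i$ commute, or $k=1$ and they generate a Heisenberg algebra with centre of weight zero.

Every mixed summand contains a circuit. Take a family satisfying the first condition that generates a subalgebra of least dimension. The $X_i$ are independent modulo the commutators of this subalgebra. If some $[X_i,X_j]$ is nonzero and has nonzero weight, it can replace $X_i$ or $X_j$ in a positively dependent family, and the new family generates a smaller subalgebra. If $k=1$ and $\alpha_0+\alpha_1=0$, the same applies to $[[X_0,X_1],X_i]$.

\begin{lem}\label{lem:circuit}
Let $\mu$ be an ergodic $V$-state, where $\fv$ contains a circuit. If $\alpha_0'\circ L=c\alpha_0$ with $\alpha_0'$ a root and $c>0$, then $c\le C$.
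\end{lem}
\begin{proof}
By Lemma~\ref{lem:real}(3) there are roots $\alpha_i'$ with $\alpha_i'\circ L=c_i\alpha_i$ and $c_i>0$. They also satisfy exactly one relation, so $c_i\asymp c$. Let $\Delta\subset\fa$ be the product of the ball of radius $\rho$ in $\bigcap\ker\alpha_i$ with the simplex $\{\alpha_i\le1\text{ for all }i\}$ in a complement. Put $g_i=\exp(e^TX_i)$. Its fixed set in $E$ is $\{\alpha_i\ge1\}$.

\emph{The sheets.} In the commuting case take the elements $g_I=\prod_{i\in I}g_i$, with signs $(-1)^{|I|}$. In the Heisenberg case take the eight proper initial subwords of the relator
\[
g_0g_1g_0^{-1}g_1^{-1}g_0^{-1}g_1g_0g_1^{-1},
\]
with alternating signs, the empty word being positive. The negative elements are then $g_0,g_1,g_0^{-1},g_1$ modulo $N_0(\K)$. Apply Lemma~\ref{lem:real}(2) to these elements and to the $g_i^{\pm1}$. After a translation, $F[g,a]=[g',La]$ for suitable $g'\in N(\K)$, with $1'=1$.

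We claim that $[g',0]$ is at distance at least $\theta c$ from $[1,0]$ for every negative $g$. If two of our elements differ on the right by $g_i^{\pm1}$, their images differ by an element whose fixed set is exactly $\{\alpha_i'\ge c_i\}$. Modulo elements fixing $E$, it is an element $u_i$ of the group of the ray through $\alpha_i'$, and $|\log u_i|\asymp c$. In the commuting case $g_I'$ is a product of such $u_i$, one for each $i\in I$. Choose a regular $b$ on which the root of the first factor is negative and the other $\alpha_i'$ are positive. The first factor is then the $U(-b)$-component of $g_I'$. It is a polynomial function of $g'_I$, so $|\log g_I'|\ge\theta c$. In the Heisenberg case, flats at bounded distance have images at bounded distance. Hence $g'\in u_iN_0(\K)$, and the same argument applies.

\emph{The filling.} Let $h:\fa\to H$ be a section given by a product of one-parameter subgroups. Consider the signed sum of the sheets $g\,h(T\Delta)$ in $S$. Their faces over $\{\alpha_i=T\}$ occur in pairs of opposite sign. Join each pair by the paths $g\exp(tX_i)h(a)$ with $|t|\le e^T$. In the commuting case add the corresponding cubes over the smaller faces of the simplex. All added pieces lie within $O(\log T)$ of the boundaries of the sheets.

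The result is the product of the ball with a $k$-cycle. This cycle lies in the product of the dilated simplex with a box of side $e^{CT}$ in the group generated by the circuit. Cone it off linearly in these coordinates and multiply by the ball. We obtain a chain $P$ of dimension $\dim\fa+1$ in $S$. It can be subdivided into $e^{CT}$ simplices of diameter at most one. Here $C$ does not depend on $\rho$, since the directions of the ball distort the box only polynomially. The part of $\partial P$ over the boundary of the ball lies within $CT$ of the corresponding part of $h(T\Delta)$. If $\rho$ is large in terms of $\kappa$ and $L$, its image under $\pi F$ stays away from $0$.

\emph{A path at constant height.} Approximate $\pi F$ on $P$ by a piecewise linear map, and take the preimage of a generic point near $0$. This is a $1$-chain. Its boundary lies within $o(T)$ of the centres of the sheets, and its total multiplicity on each sheet is the sign of the sheet times the sign of $\det L$. Hence a bounded number of paths in its support, with jumps of length $o(T)$, join the centre of the sheet $1$ to the centre of a negative sheet. Their images have bounded height and length at most $\kappa e^{CT}$. Lemma~\ref{lem:dist}(3) gives $\theta c\le C$.
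\end{proof}

In rank one the walls are points, so Lemma~\ref{lem:avg} retains no information. A quadrilateral takes its place.

\begin{lem}\label{lem:rankone}
Let $\Phi_j$ be a mixed summand of rank one, and let $V$ be the product of the other mixed $N_i$. Let $Y\in\fh$ project to a unit vector of $\fa_j$. Then $\|L(Y)\|\le C$ for every $V$-state.
\end{lem}
\begin{proof}
Let $\mathfrak z$ be the largest ideal of $\fn_j$ of weight zero. It is central, and the centre of $\fn_j/\mathfrak z$ has no zero weight. Choose an $H$-eigenvector of nonzero weight that is central modulo $\mathfrak z$, and any $H$-eigenvector whose weight has the opposite sign. Name them $X^+,X^-$, so that $X^+$ has weight $\lambda>0$ on $Y$. They form a circuit.

Fix $\kappa$. Let $m_+$, $m_-$ and $m_\pm$ be the suprema of $\|L(Y)\|$ over the $V$-states on $\cQ_\kappa$ that are also invariant under $X^+$, under $X^-$, and under both. For an ergodic state of any of these kinds, Lemma~\ref{lem:real}(3) makes $L$ diagonal with respect to two bases of roots. Hence $\|L(Y)\|$ is comparable to the multiple in that lemma for the root of $X^+$ or $X^-$. Lemma~\ref{lem:circuit} gives $m_\pm\le C$.

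For $g$ in the group generated by $X^\pm$, let $\ell_g$ be the segment $ge^{tY}$, $0\le t\le T$. Let $x=e^{sX^+}$ and $y=e^{s'X^-}$, where $s\in[0,e^{\lambda T}]$ and $s'\in[0,1]$ are independent and uniform. The segments $\ell_g,\ell_{gx}$ have their upper ends at bounded distance, and $\ell_g,\ell_{gy}$ have their lower ends at bounded distance. Let $F$ be distributed according to a $V$-state. As $T\to\infty$, the law of $F$ seen from a uniform point of $\ell_x$ or $\ell_{yx}$ accumulates on $X^+$-invariant $V$-states. Seen from $\ell_{y^{\pm1}}$, it accumulates on $X^-$-invariant $V$-states.

Go up $\ell_y$ and down $\ell_{yx}$, jump from $yx$ to $xy$, and go up $\ell_x$. This joins the two ends of $\ell_1$. The jump is by a central element of $N_0$, so it does not change the expectation of $\pi F$. Therefore
\[
\|L(Y)\|\le2m_++m_- .
\]

Now take an ergodic $X^+$-invariant $V$-state, and put $x=\exp(e^{\lambda T}X^+)$. As in the previous proof, with probability tending to one the images of $\ell_1$ and $\ell_x$ are close to two segments in flats that meet only at their upper ends. The lower ends are then at distance at least $\theta\|L(Y)\|$ in $\cC$. The identity
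\[
x=(yx^{1/2}y^{-1})(y^{-1}x^{1/2}y)
\]
gives a path from $1$ to $x$ along four segments $\ell_g$. By Lemma~\ref{lem:dist}(3), the height of its image varies by at least $\theta\|L(Y)\|T$.

Each of the four elements $g$ is the product of an element preserving the state with $y^{\pm1}$. Hence the limit states along these segments are invariant under both $X^+$ and $X^-$. Divide the segments into blocks of length $r$, and let first $T$ and then $r$ tend to infinity. By the ergodic theorem for the limit states, the expected sum of the norms of the height increments over the blocks is at most $(4m_\pm+o(1))T$. Thus $m_+\le Cm_\pm$. Symmetrically $m_-\le Cm_\pm$.
\end{proof}

\begin{prop}\label{prop:mixed}
Every drift has norm at most $C$ on $\fa_{\rm m}$.
\end{prop}
\begin{proof}
We prove this for ergodic $V$-states with $V\le N_{\rm m}$, by descending induction on $\dim V$. If $V=N_{\rm m}$, then $L^*$ permutes the rays through roots. On each summand $L$ is therefore a multiple of one of finitely many maps, and Lemma~\ref{lem:circuit} bounds the multiple.

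Otherwise, Lemma~\ref{lem:avg} and the induction hypothesis bound $L$ on $\ker\chi$ for every $\chi$ with $N_\chi\not\subset V$. If two of these kernels are distinct, we are done. If not, $\fv$ contains all root spaces off one line $\R\chi$. Suppose that their roots span $\fa^*$, and choose a basis $\gamma_i$ among them. There are roots with $\gamma_i'\circ L=c_i\gamma_i$, and $\|L\|\asymp\max c_i$. No $\gamma_i$ vanishes on $\ker\chi$, so the $c_i$ are bounded. If these roots do not span, the roots on $\R\chi$ form a summand of rank one, and Lemma~\ref{lem:rankone} bounds the remaining direction.
\end{proof}

\subsection{From bounded slopes to isometries}
From now on $\Psi$ is the union of all summands other than tree summands.

\begin{thm}\label{thm:isom}
Every cone map induces a homeomorphism of $M_\Psi$. The slopes of these maps form a finite group $\cW\subset\mathrm{GL}(\fa_\Psi)$, which permutes the walls and does not depend on the cone. For a $\cW$-invariant metric, all cone maps are isometries of $M_\Psi$. In every cone, each $w\in\cW$ is realized by a cone map that preserves the standard flat and satisfies $\pi F=w\pi$ on it.
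\end{thm}
\begin{proof}
By Lemma~\ref{lem:real}(2) and Propositions~\ref{prop:descent}, \ref{prop:onesided} and~\ref{prop:mixed}, all drifts preserve $\fa_\Psi$ and its complement, and have norm at most $C$ on $\fa_\Psi$. The same holds for slopes, so cone maps descend to $M_\Psi$.

An ergodic drift $L$ is realized on the standard flat by a cone map. By Lemma~\ref{lem:flat} the image is a flat, which we translate back. Products and inverses of such maps realize products and inverses of their slopes. Hence the ergodic drifts generate a bounded group, which preserves a Euclidean metric. Every slope is an average of ergodic drifts. Thus every cone map is $1$-Lipschitz, and since this applies to its inverse, it is an isometry. Its slopes are then orthogonal. An orthogonal map is an extreme point of the unit ball of operators, so every slope is itself an ergodic drift. Hence the slopes form a group $\cW$, realized as stated.

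Given $w\in\cW$ and a ray $\chi$ through a root, Lemma~\ref{lem:avg} writes $w$ on $\ker\chi$ as an average of drifts of ergodic $N_\chi$-states. By strict convexity almost all of these equal $w$ there. Lemma~\ref{lem:real}(3) shows that $w\ker\chi$ is a wall. Since the roots span, $\cW$ is finite.
\end{proof}

\section{Folds and their root system}\label{sec:folds}
An isometry of a tree can send a vertical line to a line that goes up and then down. It cannot produce a line that goes down and then up. We prove the corresponding statement for $M_\Psi$. Until the last subsection of Section~\ref{sec:quotient} we discard the tree summands and omit $\Psi$ from the notation.

A scaling that translates $E$ by $a$ acts on $M$, its action on $Q$ being left translation by $e^a$. Let $\cG$ be the group generated by the cone maps and the scalings. It contains $N(\K)$. By Lemma~\ref{lem:tangent} and Theorem~\ref{thm:isom}, an element of $\cG$ takes a path of velocity $b(t)$ to a path whose velocity is almost everywhere in the convex hull of $\cW b(t)$ and has the same norm. This velocity therefore lies in $\cW b(t)$.

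\subsection{A monotone quantity}
Straight segments are the unique geodesics between their endpoints, by Lemma~\ref{lem:flat} and the convexity of intersections of flats. When $N_0\ne1$ we need a little more.

\begin{lem}\label{lem:parallel}
Let $\gamma$ be the image of a straight line under an isometry of $M$. If $\gamma$ stays at bounded distance from the line $\ell(t)=([1,tb],e^{tb})$, with $b$ a regular unit vector, then $\gamma$ is a straight line in a flat $n_0E$ with $n_0\in N_0(\K)$.
\end{lem}
\begin{proof}
Let $\vartheta^t$ be the scaling given by $a_T=Ttb$. A straight line of velocity $b$ at bounded distance from $\ell$ lies over some $n_0E$, and its $Q$-component is $qe^{tb}$ with $q$ commuting with $e^b$. So it is an orbit of $\vartheta$.

The function $t-\langle\pi\gamma(t),b\rangle$ is monotone and bounded. Hence every ultralimit of $\vartheta^{-t}\gamma(t+\cdot)$ as $t\to\pm\infty$ is such a straight line. For fixed $s$, the geodesic $\gamma_s(t)=\vartheta^s\gamma(t-s)$ therefore satisfies $d(\gamma_s(t),\gamma(t))\to0$ at both ends. Apply an isometry that straightens $\gamma$. The image of $\gamma_s$ must have the same linear height, so it is straight too. Two straight lines with the same velocity whose distance tends to zero at both ends coincide. Thus $\gamma_s=\gamma$ for all $s$, and $\gamma$ is straight.
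\end{proof}

For a graded ideal $\fk\subset\fn$ and a regular vector $b$, put $d_\fk(b)=\sum_{\alpha(b)<0}\dim\fk_\alpha$.

\begin{lem}\label{lem:mono}
Let $\ell$ be a straight line with regular velocity, and let $\gamma=g\ell$ with $g\in\cG$. If $\gamma$ has regular velocities $b_1,b_2$ at times $t_1<t_2$, then $d_\fk(b_1)\le d_\fk(b_2)$.
\end{lem}
\begin{proof}
We may take $\ell$ as in Lemma~\ref{lem:parallel}. For $v\in\fn(\K)$ put $f_v(t)=|v|_{\gamma(t)}$. The sublevel sets of $f_v$ are the fixed sets on $\gamma$ of the isometries $e^{cv}$, $c\in\K$. They are intervals, since the segments of $\gamma$ are unique geodesics.

Suppose that $d_\fk(b_1)>d_\fk(b_2)$. By Lemma~\ref{lem:tangent} there are $\delta_1\in(0,t_2-t_1)$ and a subspace of $\fk(\K)$ of dimension $d_\fk(b_1)$ on which $f_v(t_1+\delta_1)\ge f_v(t_1)+\theta\delta_1$. For small $\delta$ there is also a subspace of codimension $d_\fk(b_2)$ on which $f_v(t_2+\delta)\le f_v(t_2)+\varepsilon$, where $0<\varepsilon=o(\delta)$. Take $v\ne0$ in both subspaces, scaled so that $f_v(t_2)=\varepsilon$. For positive integers $k$, consider the lines $\ell_k=g^{-1}e^{kv}\gamma$. They agree with $\ell$ on an interval $[t_1,t_1+\delta_2]$, with $\delta_2>0$ independent of $\delta$. They stay within $C\varepsilon$ of $\ell$ on $[t_1,t_2+\delta]$. The points $\ell_k(t_2)$ are pairwise at least $\theta\varepsilon$ apart.

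Write $[n,a]$ for the $\cC$-component of $\ell_k(t)$ and put $D_k(t)=D_a(n)$. This is a continuous function of $t$, comparable to the distance from the standard flat. Flats are doubling. Hence $D_k(t_2)\ge\theta'\varepsilon$ for a fixed $\theta'>0$ and some $k\le C$. Let $t\ge t_1+\delta_2$ be the first time after $t_1$ with $D_k(t)=\theta'\varepsilon$.

Rescale by $1/\varepsilon$ at $\ell(t)$ and let $\delta\to0$. The limit of $\ell_k$ is at bounded distance from the limit of $\ell$ along the whole line. By Lemma~\ref{lem:parallel}, for small $\delta$ the $\cC$-component of $\ell_k(t)$ is $[n_0m,a]$ with $n_0\in N_0(\K)$ and $D_a(m)=o(\varepsilon)$. The same holds at nearby times with the same $n_0$. Since $D_a$ is ultrametric and $D_a(n_0)$ does not depend on $a$, the function $D_k$ is constant near $t$. This contradicts the choice of $t$.
\end{proof}

Fix a complete flag of graded ideals $\fk$ of $\fn$ and put $P(b)=\sum_\fk d_\fk(b)$. The numbers $d_\fk(b)$ determine the chamber of $b$. Thus the chamber of the velocity of $\gamma$ changes only finitely often, and $P$ strictly increases at each change.

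\subsection{Piecewise affine heights}
\begin{prop}\label{prop:affine}
The group $\cG$ acts isometrically on $\cC$. For $g\in\cG$, the map $\pi g$ is affine near each point of a flat on each closed chamber based at that point.
\end{prop}
\begin{proof}
Let $z\in[Q,Q]$ act on the $Q$-component by left translation. It is a product of commutators of scalings, and its displacement is sublinear in the distance from the base point. Hence $gzg^{-1}$ sends a straight line of regular velocity $b$ to a line with mean velocity $b$ at both ends. By Lemma~\ref{lem:mono} the velocity stays in the chamber of $b$. So the slopes of $gzg^{-1}$ preserve every chamber, and they are trivial. Thus $\pi gz=\pi g+c(z)$ for a constant $c(z)$. The map $c$ is additive and $|z^k|=o(k)$, so $c=0$. The orbits of $[Q,Q]$ are connected, and the fibres of $\pi$ in $\cC$ are totally disconnected. Therefore $g$ descends to $\cC$.

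A path whose velocity stays in one closed chamber lies in a flat, by Lemma~\ref{lem:flat}. If it is a geodesic, it is straight. Hence $g$ maps a sufficiently short regular segment $[x,x']$ issuing from a given point $x$ to a straight segment. The union of the paths from $x$ to $x'$ with velocity in the closed chamber of $x'-x$ is a convex neighbourhood of $x$ in that chamber. These paths are the geodesics for the $\cW$-invariant norm $\sum_\chi|\chi|$, where the sum is over the unit normals of the walls. Their images are the corresponding paths from $gx$ to $gx'$, which all lie in one flat. An isometry between convex Euclidean sets is affine.
\end{proof}

Call the maps $\pi g$ \emph{heights} and the sets $gE$ \emph{$\cG$-flats}. A $\cG$-flat is \emph{straight} for a height if the height is affine on it. If $\pi g$ has different slopes on two adjacent pieces, their common face maps into a wall, the slopes differ by the reflection in this wall, and both pieces map to one side $\{\chi\le t\}$. We call this a \emph{fold}, and we let $\Phi^+$ be the set of rays $\chi$ that occur.

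Near an interior point of the common face, and after a translation, the two image pieces lie in $E$ and in $uE$ for some $u\in N_\chi(\K)$. Indeed they differ by an element fixing an open part of the wall. Its components off the line $\R\chi$ fix a neighbourhood of the point, and its components in $N_0N_{-\chi}$ fix the side $\{\chi\le t\}$.

\begin{prop}\label{prop:roots}
The set $\Phi^+$ is a positive system of a normal reflection subgroup $W$ of $\cW$. If $\lambda$ is positive on $\Phi^+$ and $\eta$ is a height, then $\langle\lambda,\eta\rangle$ is concave on every $\cG$-flat, and it is not affine across a fold.
\end{prop}
\begin{proof}
A line crossing a fold changes its velocity from a vector $b$ with $\chi(b)>0$ to $s_\chi b$. This gives the concavity. It also gives $P(s_\chi b)>P(b)$ for all regular $b$ with $\chi(b)>0$. So every $\chi\in\Phi^+$ is negative on a regular vector that maximizes $P$.

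One of $\pm\chi$ lies in $\Phi^+$ exactly when some piece of a wall parallel to $\ker\chi$ bounds three cells, any two of which lie in a $\cG$-flat. The last assertion of Theorem~\ref{thm:isom} shows that this condition is $\cW$-invariant. Each $s_\chi$ is a quotient of two slopes, so it lies in $\cW$. These reflections are therefore all the reflections in the group $W$ that they generate.
\end{proof}

A vector is \emph{dominant} if it is regular and positive on $\Phi^+$. If a line in a $\cG$-flat ends with a dominant velocity $b$ for some height, concavity with $\lambda=b$ shows that it has no folds. The same is true of the parallel lines, so the $\cG$-flat is straight. Now let $\eta,\eta'$ be two heights. A dominant ray for $\eta$ eventually lies in an $\eta'$-straight flat, and this flat is then $\eta$-straight. Thus \emph{any two heights have a common straight flat}.

\section{The quotient seen by the heights}\label{sec:quotient}
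Call two points of $\cC$ \emph{equivalent} if all heights agree on them. This relation is $\cG$-invariant by definition. We show that its classes are the orbits of a real normal subgroup.

\subsection{Branching along a wall}
\begin{lem}\label{lem:branch}
Let $\eta$ be a height for which $E$ is straight, with slope $w$.
\begin{enumerate}
\item If $n\in N_\chi(\K)$, then $\eta n=\eta$, except possibly when $\chi\in\Phi^+$ and $-w\chi\in\Phi^+$.
\item If $n\in N_0(\K)$, then $\eta n=\eta$.
\item A height that agrees with $\eta$ on $E$ is equal to $\eta$.
\end{enumerate}
\end{lem}
\begin{proof}
We first prove the equality in (1) on $E$. The flat $nE$ contains half of $E$. By concavity, $\eta$ can fold it only along a parallel wall, at most once, and only if $-w\chi\in\Phi^+$. In that case one of $\pm\chi$ lies in $\Phi^+$. So we must exclude a fold when $\psi=-\chi$ and $w\psi$ both lie in $\Phi^+$.

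Consider half-flats whose boundary is at finite Hausdorff distance from $\ker\psi\subset E$. Call one \emph{descending} for $\pi$ if it is straight and $\psi\pi$ is bounded above on it. Define descending half-flats for $\eta$ in the same way, using $w\psi$. A $\pi$-descending half-flat has the form $m\{\psi\le t\}$ with $m\in N_\psi N_0N_{-\psi}$ over $\K$. Its class modulo finite Hausdorff distance is determined by the $N_\psi$-component $u$ of $m$. Define the \emph{level} of the class as the value of $\psi$ where $uE$ leaves $E$. Every flat $uE$ is $\eta$-straight by the first paragraph. So the classes and their levels are the same for $\pi$ and for $\eta$. Descending half-flats with a given boundary have level bounded above, since the group $N_\psi N_0N_{-\psi}$ acts on the set $N_\psi$ of classes by polynomial automorphisms.

Suppose that $\eta$ folds $nE$ at $\psi=t_0$. For $t>t_0$, choose $u_t\in N_\psi(\K)$ with fixed set $\{\psi\ge t\}$, such that two cells of $E$ and $u_tE$ just below this wall form a fold. Such elements are obtained from one fold by scaling. On $nE$ the function $(w\psi)\eta$ increases as $\psi$ decreases from $t$ to $t_0$. It cannot also increase on entering $nu_t\{\psi\le t\}$, because $-w\psi\notin\Phi^+$. Hence
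\[
n\{t_0\le\psi\le t\}\ \cup\ nu_t\{\psi\le t\}
\]
is an $\eta$-descending half-flat whose boundary does not depend on $t$. Its level is bounded above. But its class is the image of $u_t$ under the polynomial automorphism given by $n$, which is unbounded as $t\to\infty$. This contradiction proves (1) on $E$.

For (3) we may assume that one of the heights is $\pi$, and call the other $\eta$. Then $w=1$ and there is no exceptional case. The set of $n$ with $\eta n=\pi$ on $E$ is thus stable under right multiplication by root elements. These generate $N(\K)$, so $\eta=\pi$. Now (1) follows everywhere. In (2), $nE$ is at bounded distance from $E$, so by concavity $\eta n=\eta+c$ on $E$. Translates of heights are heights, so this holds everywhere by (3). The orbits of $n$ are bounded, so $c=0$.
\end{proof}

Let $R$ be the group of all $n\in N(\K)$ such that $\eta n=\eta$ for every height $\eta$ for which $E$ is straight. It contains $N_0(\K)$ and all $N_\chi(\K)$ with $\chi\notin\Phi^+$. Thus
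\begin{equation}\label{eq:RU}
N(\K)=R\,U(b)(\K)\qquad\text{for dominant }b .
\end{equation}
This has the following consequence.
\begin{equation}\label{eq:asym}
\parbox{0.85\textwidth}{For any two heights $\eta',\eta$ there is an affine map $A$ such that $\eta=A\eta'$ far along every ray that is straight and dominant for $\eta'$.}
\end{equation}
Indeed, we may assume that $\eta'=\pi$ and that $E$ is straight for $\eta$. By~\eqref{eq:RU} the ray eventually lies in $rE$ for some $r\in R$.

\subsection{A normal subgroup}
\begin{prop}\label{prop:normal}
The group $R$ is the exponential of a graded ideal of $\fn(\K)$, and its orbits are the equivalence classes.
\end{prop}
\begin{proof}
\emph{Algebraic structure.} The group $R$ is normalized by the scalings. By the inverse function theorem, sums and differences of a bounded number of real scalings fill a neighbourhood of zero among the operators that are scalar on each root space and vanish on $\fn_0$. Multiplying by large scalings, we see that the ring generated by the scalings contains all such operators over $\K$. Since $R\supset N_0(\K)$, its successive quotients in the central series of $N(\K)$ are $\K$-subspaces. Hence $R$ is closed under roots, and $\log R$ is a rational subalgebra by the Mal'cev correspondence. It is invariant under the ring above, so it is a graded $\K$-subalgebra.

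\emph{The points $x\in E$ and $rx$ are equivalent.} Let $r\in R$ and let $\eta$ be any height. Every regular ray of $E$ is dominant for some height $\eta'$ for which $E$ is straight. By~\eqref{eq:asym}, $\eta r=\eta$ far along this ray. For dominant $\lambda$, the functions $\langle\lambda,\eta\rangle$ and $\langle\lambda,\eta r\rangle$ on $E$ are minima of finitely many affine functions whose gradients have equal length. Each of these affine functions is attained far along an open set of directions. So the two minima are equal.

\emph{The converse.} Let $\eta^-$ be a height whose slope on $E$ is the longest element $w_0$ of $W$. Suppose that $nx$ is equivalent to $x\in E$, and let $b$ be dominant. On the ray $n(x+tb)$ we have $\eta^-=\eta^-(x)+tw_0b$ at $t=0$, and also for large $t$ by~\eqref{eq:asym}. So the ray is $\eta^-$-straight. An $\eta^-$-straight flat containing it is $\pi$-straight, and hence is some $n_1E$. Let $\eta$ be any height for which $E$ is straight. Apply~\eqref{eq:asym} to $\pi,\eta$ and to $\eta^-,\eta$. It gives $\eta n_1=\eta$ far along both ends of every line of direction $b$ in $E$. By concavity this holds on all of $E$. Thus $n_1\in R$ by Lemma~\ref{lem:branch}(3), and $nx\in Rx$.

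\emph{Normality.} An element $u\in U(b)(\K)$ fixes some $x\in E$, so it preserves the class $Rx$. Hence the polynomial map $r\mapsto Ruru^{-1}$, from $R$ to the affine space $R\backslash N(\K)$, has image of bounded size. It is therefore constant. Now use~\eqref{eq:RU}.
\end{proof}

In particular $R$ preserves every height. The two cells of a fold are separated by a height, so $R$ contains no $N_\psi(\K)$ with $\psi\in\Phi^+$.

\begin{prop}\label{prop:realR}
We have $R=\exp\fr(\K)$, where $\fr$ is the real ideal generated by the $\fn_\chi$ with $\chi\notin\Phi^+$. The form $\tr\fr$ is $\cW$-invariant. The set $\Phi^+$, and hence $\fr$, is the same for all cones.
\end{prop}
\begin{proof}
Put $R'=\exp\fr(\K)\subset R$. The quotient $\fn/\fr$ is generated by root spaces in an open half-space, so it has no zero weight. It is enough to show that $R\cap N_\psi(\K)\subset R'$ for $\psi\in\Phi^+$. Let $g\in\cG$ act on $E$ as $s_\psi$. Put $\eta=\pi g^{-1}$, $o=[1,0]$ and $E^-=\{\psi\le0\}$.

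Let $\Omega$ be the set of real $u\in N_\psi$ such that $ux\notin Rx$ whenever $\psi(x)<0$. Its complement lies in a proper real subspace, because $\log R\cap\fn_\psi(\K)$ has a proper reduction modulo elements of negative size. So $\Omega$ is Zariski dense. For $u\in\Omega$, the height $\eta$ folds $uE$ along $\ker\psi$. Otherwise an $\eta$-straight flat would contain $u\{\psi\ge-\varepsilon\}$. Its preimage under $g$ would be $nE$ with $n\in N_{-\psi}(\K)\subset R$, so its points would be equivalent to points of $E$. Thus $uE^-$ is descending for both $\pi$ and $\eta$, in the sense that $\psi\pi$ and $\psi\eta$ decrease into it.

Take $r\in R\cap N_\psi(\K)$. The flat $g(rE)$ is straight, so $g(ro)=no$ for some $n\in N_{-\psi}(\K)$. By Zariski density, $n$ is a product of elements $un_iu^{-1}$ with $u\in\Omega$ and $n_i\in N_{-\psi}(\K)$. Consecutive partial products send $o$ to points of the half-flats $muE^-$ and $mun_iE^-$, where $m\in R$. These half-flats eventually coincide. They are $R$-translates of $uE^-$, so they are $\eta$-descending. Their images under $g^{-1}$ are $\pi$-descending and eventually coincide. Hence they differ by a conjugate of an element of $N_{-\psi}(\K)$. It follows that $ro\in R'o$. So $R\cap N_\psi(\K)$ has bounded size modulo $R'$, and it lies in $R'$.

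Now let $g$ act on $E$ as $w\in\cW$. It maps the flats that are pointwise equivalent to $E$ and contain $\{\chi\ge0\}$ onto the corresponding flats for $w\chi$. Elements of $\cG$ preserve exponents. By~\eqref{eq:exp},
\begin{equation}\label{eq:trace}
\tr\fr_\chi=(\tr\fr_{w\chi})\circ w .
\end{equation}
Summation gives the invariance of $\tr\fr$. Taking $w=s_\psi$ gives $\|\tr\fn_{-\psi}\|=\|\tr\fr_\psi\|<\|\tr\fn_\psi\|$ for $\psi\in\Phi^+$. The reflection $s_\psi$ is realized in every other cone too. There~\eqref{eq:trace} and this inequality force $\fr_\psi\ne\fn_\psi$, so $\psi$ is a folding ray in that cone as well.
\end{proof}

Crossing a fold does not change the coset of a slope modulo $W$, and any two flats are joined by a chain of flats sharing half-spaces. Together with Theorem~\ref{thm:isom} and Propositions~\ref{prop:affine}, \ref{prop:roots}, \ref{prop:normal} and~\ref{prop:realR}, this proves Theorem~\ref{thm:C}.

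\subsection{Restoring the tree summands}
We return to the full group and write $R=\exp\fr$. A sum of roots from different irreducible factors of $W$ is not a root of $N/R$. Hence
\[
N/R=\prod_i\bar N_i ,
\]
with one factor for each irreducible factor of $W$ and one for each tree summand. Let $\cC_i$ be the model of $\bar N_i$. It is a real tree when the roots of $\bar N_i$ lie on one ray.

\begin{prop}\label{prop:summary}
There is a subgroup of finite index in the quasi-isometry group of $S$, whose members we call \emph{admissible}, with the following properties. The admissible maps form a closed subset of each $\cQ_\kappa$. A cone map obtained from them has slopes in $W$ on $\fa_\Psi$, and it induces a bi-Lipschitz homeomorphism of each $\cC_i$.
\end{prop}
\begin{proof}
Attach to a cone map its coset in $\cW/W$ and its permutation of the tree summands. This class is multiplicative and passes to ultralimits of cone maps with the same $\kappa$. It can be read from the restriction to any ball. Consequently there is $T_0(\kappa)$ such that each $F\in\cQ_\kappa$ has a well-defined approximate class on each ball of radius $T\ge T_0$. Changing the radius by a factor at most two, or moving the centre by at most $T$, leads to the same cone map. So after enlarging $T_0$ the class is independent of the ball. It is locally constant on $\cQ_\kappa$ and defines a homomorphism to a finite group. Take its kernel.

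The model of $N/R$ is the product of the $\cC_i$ and a Euclidean space. An admissible cone map sends paths in the direction of one factor to paths in the same direction. So it is a product.
\end{proof}

\section{Recognizing the factors}\label{sec:factors}
\subsection{Factors of higher rank}
We use the theory of Moufang buildings from \cite{Ti74,AB08}. A \emph{root elation} for a half-apartment fixes every chamber having a panel in its interior. In a thick irreducible spherical building of rank at least two, a root elation is determined by the image of one apartment containing the half-apartment. The building is \emph{Moufang} if root elations are always transitive on these apartments. In an infinite Moufang building they generate a simple group with a Tits system.

\begin{prop}\label{prop:iwasawa}
If $\bar N=\bar N_i$ has rank at least two, then the projection $N\to\bar N$ extends to a surjective homomorphism $p_i$ from $S$ to the Iwasawa group $X_i$ of an irreducible symmetric space, and $\cC_i=\Cone(X_i)$.
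\end{prop}
\begin{proof}
\emph{A Moufang building.} For a face $\tau$ of the Coxeter complex of this factor of $W$, let $\bar N_\tau$ be the subgroup whose roots are nonnegative on $\tau$. For $k=\R$ or $\K$, let $\Delta(k)$ be the complex whose faces over $\tau$ are the cosets in $\bar N(k)/\bar N_\tau(k)$. Then $\Delta(\K)$ is the set of translates of Weyl cones in flats of $\cC_i$, modulo finite Hausdorff distance. A height has finitely many folds on a flat, so it is affine on a subsector of each Weyl sector. Hence the elements of $\cG$ with slopes in $W$ act on $\Delta(\K)$, and they act transitively on chambers.

Take the boundaries of the images of $\cG$-flats as apartments. The dominant chamber $c$ is fixed by $\bar N$. The apartments containing it come from straight flats, which are permuted transitively by $\bar N(\K)$ and cover $\Delta(\K)$. Thus any two chambers lie in an apartment, and two apartments with a common chamber are related by an isomorphism fixing their intersection. So $\Delta(\K)$ is a thick building.

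The group $\bar N_\psi(\K)$ is transitive on the apartments containing the half-apartment $\{\psi\ge0\}$. If $\psi$ is positive on a panel $\tau$, its conjugates by $\bar N_\tau$ have roots positive on $\tau$. So it fixes every chamber containing $\tau$ and consists of root elations. Conjugation by $\cG$ gives the elations for the other half-apartments.

\emph{Passing to the reals.} The uniqueness of root elations holds in every elementarily equivalent building. By Beth's definability theorem, each elation is definable with parameters in the complex $\Delta(\K)$. Hence it is semialgebraic. By the Tarski--Seidenberg principle, $\Delta(\R)$ is a Moufang building with semialgebraic root elations, and the $\bar N_\psi(\R)$ are root groups.

Let $G$ be its group of semialgebraic type-preserving automorphisms. An element fixing the standard apartment normalizes the root groups. So the group $Z$ of such elements is the real algebraic group of automorphisms of $\bar N$ that preserve each $\bar N_\psi$. The Bruhat decomposition $G=\bigsqcup\bar NwZ\bar N$ makes $G$ a semialgebraic group, and hence a Lie group \cite{Pi88}. The subgroup $G^\dagger$ generated by the root groups is connected, normal and abstractly simple, and its centralizer is trivial. Thus $G^\dagger$ is a simple Lie group of finite index in $G$.

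\emph{The minimal parabolic.} The Lie algebra of $\bar N$ is the derived algebra of its extension by the real scalings, so $\bar N$ is unipotent in $G^\dagger$. Its normalizer contains the stabilizer $B$ of $c$. By the Borel--Tits theorem \cite{BT71}, some parabolic subgroup $P\supset B$ contains $\bar N$ in its unipotent radical $P_u$. If $P\ne B$, then $P$ contains a simple reflection of the Tits system, and $P_u$ contains two opposite root groups. These generate a group that is doubly transitive on an infinite set, which a nilpotent group cannot be. So $P=B$. Since $\dim P_u=\dim G^\dagger/B=\dim\bar N$, we get $P_u=\bar N$.

The group $P_u$ has finitely many orbits on $G^\dagger/P$. Distinct fixed points of the split centre of a Levi subgroup lie in distinct $P_u$-orbits. So there are finitely many of them, and the identity component of the Levi subgroup fixes them all. It thus lies in every Weyl conjugate of $P$. As the root system of $G^\dagger$ is irreducible, the Levi subgroup has no roots, and $P$ is minimal.

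Therefore $Z$ is the product of a compact group and a split torus $A$, whose dimension is the rank of the building. The group $H$ acts on $\bar N$ through $Z$ with positive eigenvalues, hence through $A$. It maps onto $A$ by dimension. This gives $p_i:S\to\bar N\rtimes A$.
\end{proof}

\begin{prop}\label{prop:higher}
In this situation, for every admissible $F\in\cQ_\kappa$ there is an isometry $\bar F$ of $X_i$ such that $d(p_iF,\bar Fp_i)$ is bounded in terms of $\kappa$.
\end{prop}
\begin{proof}
Put $u=p_iF$. Admissible cone maps are type-preserving isometries of $\Cone(X_i)$. Hence the distance $\vec d$ with values in the Weyl chamber satisfies
\begin{equation}\label{eq:vector}
\vec d(ux,ux')=\vec d(p_ix,p_ix')+o\bigl(d(x,x')\bigr),
\end{equation}
uniformly in $F$, $x$ and $x'$. Geodesics of $X_i$ lift through every point of $S$ to uniformly Lipschitz paths. Fix a generic regular direction. By~\eqref{eq:vector}, $u$ sends lifts of geodesics in this direction to uniformly regular quasi-geodesics. By the Morse lemma of \cite[Theorem~1.3]{KLP18}, such a ray lies within a uniform distance of a Weyl sector, and such a line lies within a uniform distance of a flat.

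Lifts of asymptotic rays have images at distance $o(t)$, again by~\eqref{eq:vector}. So we obtain a well-defined map on the chambers at infinity. It is continuous by the uniformity of the Morse lemma, and a quasi-inverse of $F$ gives its inverse. It preserves the Tits angles between points of our generic type, so it preserves the adjacency of chambers. A continuous automorphism of the Tits building of an irreducible symmetric space of higher rank is induced by an isometry $\bar F$ \cite[\S16]{Mo73}. The point $u(x)$ is uniformly close to the $\bar F$-image of every flat through $p_ix$. Hence it is uniformly close to $\bar Fp_ix$.
\end{proof}

\subsection{Factors of rank one}
Suppose that the roots of $\bar N=\bar N_i$ lie on one ray $\chi$. The kernel of $\chi$ in $H$ acts unipotently on $\bar N$. If this action is trivial, we obtain a surjective homomorphism $p_i$ from $S$ to a purely real Heintze group $X_i=\bar N\rtimes\R$. Otherwise we call the factor \emph{twisted}. In both cases the tree $\cC_i$ has a distinguished upper end.

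\begin{prop}\label{prop:heintze}
\leavevmode
\begin{enumerate}
\item If the factor is not twisted, every admissible $F\in\cQ_\kappa$ induces a quasi-isometry $\bar F$ of $X_i$. Its constants and $d(p_iF,\bar Fp_i)$ are bounded in terms of $\kappa$.
\item If the factor is twisted, or if $X_i$ is not of Carnot type, every admissible cone map fixes the upper end of $\cC_i$.
\end{enumerate}
\end{prop}
\begin{proof}
In (1), the distances $d(p_iFx,p_iFx')$ and $d(p_ix,p_ix')$ are uniformly comparable up to an error $o(d(x,x'))$. Hence lifts of geodesics are sent to uniform quasi-geodesics, whose ends do not depend on the lift. By the Morse lemma, $p_iFx$ is close to the centre of the image of any ideal triangle centred at $p_ix$. So $p_iF$ factors through $p_i$ up to bounded error. The induced map is coarsely Lipschitz, and a quasi-inverse of $F$ induces its quasi-inverse. If $X_i$ is not of Carnot type, all its quasi-isometries fix the distinguished boundary point \cite{Ca17}. This gives (2) in that case.

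Suppose that the factor is twisted. The group $S$ acts on $\bar N$ by affine maps, and hence on $\Sigma=\bar N\cup\{\infty\}$. Let $X_0$ be the Heintze group defined by the scalings of $\bar N$, so that $\partial X_0=\Sigma$. Put $p_0(s)=(s\cdot1,\chi\pi s)\in X_0$. On the ball of radius $T$ this map is Lipschitz up to an error $O(\log T)$, and it induces the projection $\Cone(S)\to\cC_i$.

Call a Lipschitz ray $\gamma$ in $S$ \emph{escaping} if $p_0\gamma(t)$ leaves the base point at linear speed. Then $p_0\gamma$ converges to a point $\xi\in\Sigma$, and the Gromov product of $p_0\gamma(t)$ with $\xi$ grows linearly. Since cone maps are bi-Lipschitz on the tree, $F\gamma$ is escaping, and its limit $F_*\xi$ depends only on $\xi$. Every $\xi$ is the limit of an escaping ray: lift a geodesic ray of the Heintze group $\bar N\rtimes e^{\R Y_0}$, where $Y_0\in\fh$ is fixed with $\chi(Y_0)>0$. For these rays the convergence is uniform in $F$ and $\xi$. So $F_*\xi$ is jointly continuous. The construction respects composition, and on left translations it gives the affine action. In particular $F_*$ is a homeomorphism.

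It is enough to show that $F_*\infty=\infty$. Otherwise we may translate so that $F_*1=\infty$. Choose $Y\in\ker\chi$ acting nontrivially on $\bar N$. A subsequence of $F\cdot e^{tY}$ converges to an admissible map $G$. The affine maps $a_t=F(e^{tY})^{-1}$ satisfy
\[
a_t(F_*\xi)=(F\cdot e^{tY})_*(e^{-tY}\xi).
\]
Taking $\xi=1$ gives $G_*1=\infty$, so $G_*\infty$ lies in $\bar N$. For $\xi$ outside the fixed set of $Y$ we have $e^{-tY}\xi\to\infty$. Thus $a_t$ converges to the constant $G_*\infty$ on an open set. The $a_t$ are polynomial maps of bounded degree, so they converge to this constant on all of $\bar N$. But the unipotent flow has a fixed point $\xi\ne1$, and there $a_t(F_*\xi)\to G_*\xi\ne G_*\infty$. This is a contradiction.
\end{proof}

\section{Haar measure and the exact sequence}\label{sec:group}
So far no discrete group has been involved. Let $\varphi:\Gamma\to S$ be a quasi-isometry, and let $q_\gamma$ be the resulting quasi-action on $S$. After passing to a subgroup of finite index, all $q_\gamma$ are admissible. We use the right invariance of counting measure on $\Gamma$ twice: first to compute the modular function, and then to show that $\Gamma$ acts discretely on the quotient.

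\subsection{The modular function}
Put $\beta=\tr\fn$. Multiplying a left Haar measure of $S$ by $e^{\beta\pi}$ gives a right Haar measure.

\begin{lem}\label{lem:folner}
There are no $v\in\fa$ and $\varepsilon>0$ such that $\beta(Lv)\ge\varepsilon$ for all slopes $L$ of all cone maps obtained from the $q_\gamma$.
\end{lem}
\begin{proof}
Suppose otherwise, and lift $v$ to $Y\in\fh$. For large $t$ we then have $\beta\pi q_\gamma(e^{tY})-\beta\pi q_\gamma(1)\ge\varepsilon t/2$ for all $\gamma$. Choose $\gamma_0$ with $\varphi(\gamma_0)$ close to $e^{tY}$. The weight $m=e^{\beta\pi\varphi}$ on $\Gamma$ satisfies $m(\gamma\gamma_0)\ge2m(\gamma)$ for all $\gamma$. Hence $m(A\gamma_0)\ge2m(A)$ for every finite set $A$. On the other hand, $S$ is amenable, so it has right F\o lner sets for its right Haar measure. The preimages $A$ of their bounded thickenings satisfy $m(A\gamma_0\setminus A)=o(m(A))$. This is a contradiction.
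\end{proof}

Apply the lemma to $\pm v$, where $v\in\fa_\Psi$ is fixed by $W$. It gives $\beta(v)=0$. The roots of $N/R$ vanish on $v$, so $(\tr\fr)(v)=0$. Since $\tr\fr$ is a $W$-invariant form on $\fa_\Psi$, we conclude that
\begin{equation}\label{eq:tr0}
\tr\fr=0 .
\end{equation}

Next let $v$ be the upward direction of a factor of rank one. Then $\beta(v)>0$ by~\eqref{eq:tr0}. If every admissible cone map fixed the upper end of $\cC_i$, all slopes in the lemma would multiply $v$ by positive numbers bounded away from zero. So by Proposition~\ref{prop:heintze}, each such factor is untwisted and of Carnot type.

We obtain a surjective homomorphism $p=(p_i):S\to X=\prod X_i$. Its kernel $S_0$ is connected, and its root spaces are those of $\fr$. By~\eqref{eq:tr0}, conjugation by $S$ preserves Haar measure on $S_0$. This is~\eqref{eq:mod}. In particular $S_0$ is unimodular.

\subsection{Discreteness}
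By Propositions~\ref{prop:higher} and~\ref{prop:heintze}, $\Gamma$ acts isometrically on the factors of higher rank and quasi-acts coboundedly on the others. A cobounded quasi-action on a Heintze group of Carnot type is quasi-conjugate to an isometric action for some left-invariant Riemannian metric. This is \cite[Corollary~1.2]{DFX23}, and for the hyperbolic plane it is \cite{Ma06}. So there is a homomorphism $\Gamma\to G=\prod\Isom(X_i)$ whose orbit map agrees with $p\varphi$, up to bounded error and a quasi-isometry of $X$. Let $\bar\Gamma$ be the closure of its image. It is cocompact in $G$.

\begin{prop}\label{prop:discrete}
All $X_i$ are symmetric, and $\bar\Gamma$ is discrete.
\end{prop}
\begin{proof}
Choose a continuous section $\sigma$ of $p$ and write $\varphi(\gamma)=r(\gamma)\,\sigma(p\varphi(\gamma))$ with $r(\gamma)\in S_0$. Let $B_k$ be right F\o lner sets of $S_0$. For a bounded function $f$ on $\Gamma$ supported over a bounded subset of $X$, take an ultralimit
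\[
\tau(f)=\lim_k\frac1{\operatorname{vol}B_k}\sum_{r(\gamma)\in B_k}f(\gamma).
\]
Over a bounded subset of $X$, right translation by a fixed element of $\Gamma$ multiplies $r(\gamma)$ on the right by elements of a compact set. So $\tau$ is right invariant. In the coordinates $r\sigma(x)$, left Haar measure on $S$ is the product of the left Haar measures, by~\eqref{eq:mod}. Hence the masses that $\tau$ gives to the preimages of balls of a fixed large radius are bounded above and below, independently of the centre.

On $C_c(\bar\Gamma)$ the functional $\tau$ is a right Haar measure. It gives comparable masses to all left translates of a compact neighbourhood of the identity. So $\bar\Gamma$ is unimodular. Then the compact space $G/\bar\Gamma$ carries a relatively invariant measure, which is finite and hence invariant. Thus $G$ is unimodular. The isometry group of a homogeneous Heintze space either fixes a boundary point, in which case it is not unimodular, or is that of a rank one symmetric space \cite[Proposition~5.10 and Theorem~7.3]{CCMT15}. So every $X_i$ is symmetric. Being completely solvable and simply transitive, it is the Iwasawa group. By the Borel density theorem, the identity component of $\bar\Gamma$ is a product of simple factors of $G^\circ$.

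The group $\Gamma$ is quasi-isometric to an amenable locally compact group, so it has Yu's property~A. That is, there are finite sets $A_k\subset\Gamma$ and maps $\zeta_k:\Gamma\to\operatorname{Prob}(A_k)$ such that
\[
\sup_{x\in\Gamma}\|\gamma\,\zeta_k(x\gamma)-\zeta_k(x)\|_1\longrightarrow0\qquad(\gamma\in\Gamma).
\]
The vector-valued functional $f\mapsto\tau(f\zeta_k)$ on $C_c(\bar\Gamma)$ has a density with respect to Haar measure. These densities are measurable maps $\bar\Gamma\to\operatorname{Prob}(A_k)$ with the same asymptotic equivariance. So the image of $\Gamma$ acts amenably on $\bar\Gamma$ by translations. By Zimmer's theorem, a Lie group on which a countable dense subgroup acts amenably has solvable identity component \cite{Zi87}. Hence $\bar\Gamma$ is discrete.
\end{proof}

\subsection{The kernel}
We use the following height theorem \cite{OA26}. Let $S_0$ be unimodular and completely solvable, with height map $\pi_0$. There is a finite linear group such that every quasi-isometry $F$ of $S_0$ satisfies $\|\pi_0F(s)-\pi_0F(1)-A_F\pi_0(s)\|\le B$ for some $A_F$ in this group. The bound $B$ depends only on $S_0$ and the constants of $F$.

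\begin{proof}[Proof of Theorem~\ref{thm:A}]
We have proved (1), and we have shown that the image $\Gamma_X$ of a subgroup of finite index is a uniform lattice. Let $\Lambda$ be the kernel. Since $\Gamma_X$ is discrete, $\varphi(\Lambda)$ is at finite Hausdorff distance from $S_0$. So $\Lambda$ is coarsely equivalent to the connected group $S_0$. It is therefore finitely generated and quasi-isometric to $S_0$.

The rest follows the deduction in \cite{OA26}. We repeat it because $S_0$ is not known to have a lattice. The group $\Lambda$ is amenable, since $S_0$ is amenable and unimodular. On a subgroup of finite index the linear parts $A_F$ are trivial. There the height shift is a quasimorphism, and by amenability it is at bounded distance from a homomorphism to a vector space. Words in a finitely generated subgroup of the kernel give paths of bounded height. The estimate in the proof of Lemma~\ref{lem:dist}(3) shows that such a subgroup has polynomial growth, so it is virtually nilpotent \cite{Gr81}. Thus $\Lambda$ is elementary amenable.

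The manifold $S_0$ is uniformly contractible and has bounded geometry. Hence $\Lambda$ has type $\mathrm{FP}_\infty$, and $H^*(\Lambda,\Z\Lambda)\cong H_c^*(S_0)$ is a single copy of $\Z$ \cite{Ro03}. An elementary amenable group of type $\mathrm{FP}_\infty$ is virtually solvable and has finite virtual cohomological dimension \cite{KMN09}. So $\Lambda$ is virtually a solvable Poincar\'e duality group. Such groups are polycyclic \cite[Theorem~9.23]{Bi81}.
\end{proof}

\section{Consequences for groups and homogeneous spaces}\label{sec:cons}
\begin{proof}[Proof of Corollary~\ref{cor:B}]
A uniform lattice is quasi-isometric to its ambient group. A connected homogeneous Riemannian manifold is quasi-isometric to the identity component of its isometry group. So Theorem~\ref{thm:A} applies in (a). If $X$ is a point, the group is virtually polycyclic. Otherwise $\Gamma_X$ contains a nonabelian free subgroup, which lifts. Part (b) is the contrapositive of Theorem~\ref{thm:A}(1).
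\end{proof}

The proof gives more than~\eqref{eq:mod}. The root spaces of $\ker p$ are those of the ideal generated by the $\fn_\chi$ for which $\chi$ contains no root of $X$. Consider a SOL-like group $(N_+\times N_-)\rtimes\R$ with both factors nontrivial. If $X$ were not a point, this ideal would be $\fn_+$ or $\fn_-$, contrary to~\eqref{eq:tr0}. So such a group can be quasi-isometric to a finitely generated group only if it is unimodular, as shown in \cite{DN26}. In particular the group $\R^5\rtimes\R$ with weights $2,1,1,-1,-1$ is excluded. The example after Theorem~\ref{thm:A} has the same weights, but there the root space of weight $2$ carries the negative root space onto the root space of weight $1$, and the ideal has trace zero.

\begin{thebibliography}{GSWW26}\small
\bibitem[AB08]{AB08} P. Abramenko and K. Brown, \emph{Buildings: Theory and Applications}, Springer, 2008.
\bibitem[Bi81]{Bi81} R. Bieri, \emph{Homological Dimension of Discrete Groups}, 2nd ed., Queen Mary College, 1981.
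\bibitem[BT71]{BT71} A. Borel and J. Tits, \'El\'ements unipotents et sous-groupes paraboliques de groupes r\'eductifs I, \emph{Invent. Math.} 12 (1971).
\bibitem[BFH22]{BFH22} A. Brown, D. Fisher and S. Hurtado, Zimmer's conjecture: subexponential growth, measure rigidity, and strong property (T), \emph{Ann. of Math.} 196 (2022).
\bibitem[CCMT15]{CCMT15} P.-E. Caprace, Y. Cornulier, N. Monod and R. Tessera, Amenable hyperbolic groups, \emph{J. Eur. Math. Soc.} 17 (2015).
\bibitem[Ca17]{Ca17} M. Carrasco Piaggio, Orlicz spaces and the large scale geometry of Heintze groups, \emph{Math. Ann.} 368 (2017).
\bibitem[Co08]{Co08} Y. Cornulier, Dimension of asymptotic cones of Lie groups, \emph{J. Topol.} 1 (2008).
\bibitem[DN26]{DN26} S. Deng and J. Ni, The modular function of a group quasi-isometric to a horospherical product, arXiv:2611.38766.
\bibitem[DFX23]{DFX23} T. Dymarz, D. Fisher and X. Xie, A fibered Tukia theorem for nilpotent Lie groups, \emph{Ann. Fenn. Math.} 48 (2023).
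\bibitem[DFX25]{DFX25} T. Dymarz, D. Fisher and X. Xie, A Tukia-type theorem for nilpotent Lie groups and quasi-isometric rigidity of solvable groups, arXiv:2304.12498.
\bibitem[EF97]{EF97} A. Eskin and B. Farb, Quasi-flats and rigidity in higher rank symmetric spaces, \emph{J. Amer. Math. Soc.} 10 (1997).
\bibitem[EFW07]{EFW07} A. Eskin, D. Fisher and K. Whyte, Quasi-isometries and rigidity of solvable groups, \emph{Pure Appl. Math. Q.} 3 (2007).
\bibitem[EFW12]{EFW12} A. Eskin, D. Fisher and K. Whyte, Coarse differentiation of quasi-isometries I, \emph{Ann. of Math.} 176 (2012).
\bibitem[EFW13]{EFW13} A. Eskin, D. Fisher and K. Whyte, Coarse differentiation of quasi-isometries II, \emph{Ann. of Math.} 177 (2013).
\bibitem[Fe22]{Fe22} T. Ferragut, Geometric rigidity of quasi-isometries in horospherical products, arXiv:2211.04093.
\bibitem[Gr81]{Gr81} M. Gromov, Groups of polynomial growth and expanding maps, \emph{Publ. Math. IH\'ES} 53 (1981).
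\bibitem[Gr93]{Gr93} M. Gromov, \emph{Asymptotic Invariants of Infinite Groups}, Cambridge Univ. Press, 1993.
\bibitem[GSWW26]{GSWW26} D. Groves, E. Stark, G. Walsh and K. Whyte, Hyperbolic spaces with geometric and geometrically finite quasi-actions are symmetric, arXiv:2604.13898.
\bibitem[KLP18]{KLP18} M. Kapovich, B. Leeb and J. Porti, A Morse lemma for quasigeodesics in symmetric spaces and euclidean buildings, \emph{Geom. Topol.} 22 (2018).
\bibitem[KL97]{KL97} B. Kleiner and B. Leeb, Rigidity of quasi-isometries for symmetric spaces and Euclidean buildings, \emph{Publ. Math. IH\'ES} 86 (1997).
\bibitem[KL01]{KL01} B. Kleiner and B. Leeb, Groups quasi-isometric to symmetric spaces, \emph{Comm. Anal. Geom.} 9 (2001).
\bibitem[KSTT05]{KSTT05} L. Kramer, S. Shelah, K. Tent and S. Thomas, Asymptotic cones of finitely presented groups, \emph{Adv. Math.} 193 (2005).
\bibitem[KMN09]{KMN09} P. Kropholler, C. Mart\'inez-P\'erez and B. Nucinkis, Cohomological finiteness conditions for elementary amenable groups, \emph{J. Reine Angew. Math.} 637 (2009).
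\bibitem[Ma06]{Ma06} V. Markovic, Quasisymmetric groups, \emph{J. Amer. Math. Soc.} 19 (2006).
\bibitem[Mo73]{Mo73} G. D. Mostow, \emph{Strong Rigidity of Locally Symmetric Spaces}, Princeton Univ. Press, 1973.
\bibitem[MST26]{MST26} M. Mukherjee, S. Samanta and S. Thandar, Cohomology and multiplicative gaps for quasi-isometries of nilpotent groups, arXiv:2610.13055.
\bibitem[OA26]{OA26} OpenAI, Quasi-isometric recognition of virtually polycyclic groups, preprint, September 2026, \texttt{github.com/openai/math}.
\bibitem[Os02]{Os02} D. Osin, Exponential radicals of solvable Lie groups, \emph{J. Algebra} 248 (2002).
\bibitem[Pa89]{Pa89} P. Pansu, M\'etriques de Carnot--Carath\'eodory et quasiisom\'etries des espaces sym\'etriques de rang un, \emph{Ann. of Math.} 129 (1989).
\bibitem[Pe11]{Pe11} I. Peng, Coarse differentiation and quasi-isometries of a class of solvable Lie groups I, II, \emph{Geom. Topol.} 15 (2011).
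\bibitem[Pi88]{Pi88} A. Pillay, On groups and fields definable in o-minimal structures, \emph{J. Pure Appl. Algebra} 53 (1988).
\bibitem[Ro03]{Ro03} J. Roe, \emph{Lectures on Coarse Geometry}, Amer. Math. Soc., 2003.
\bibitem[Sh04]{Sh04} Y. Shalom, Harmonic analysis, cohomology, and the large-scale geometry of amenable groups, \emph{Acta Math.} 192 (2004).
\bibitem[Ti74]{Ti74} J. Tits, \emph{Buildings of Spherical Type and Finite BN-Pairs}, Springer, 1974.
\bibitem[Zi87]{Zi87} R. Zimmer, Amenable actions and dense subgroups of Lie groups, \emph{J. Funct. Anal.} 72 (1987).
\end{thebibliography}
\end{document}
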